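\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title{A note on similar simplices in high dimensional point sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for $d\geq 18$, a set of $n$ points in $\RR^d$ spans $O(n^{d/2})$ similar copies of any given simplex if $d$ is even, and $O(n^{d/2-1/6})$ if $d$ is odd. Both bounds are attained, which answers a question of Erd\H{o}s and Purdy in these dimensions. The proof rests on induction with partitioning polynomials of bounded degree.
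\end{abstract}

\section{Introduction}
The purpose of this note is to determine how many mutually similar simplices $n$ points can span in a space of large fixed dimension. For $1\leq k\leq d$, let $S_{k,d}(n)$ be the largest number of mutually similar $k$--dimensional simplices with vertices in an $n$--point subset of $\RR^d$. The problem of estimating $S_{k,d}(n)$ is due to Erd\H{o}s and Purdy; see \cite{EP} and \cite[Section 6.1, Problem 10]{BMP}. Define
\[
\sigma(d)=\begin{cases} d/2,& d\text{ even},\\ d/2-1/6,& d\text{ odd}.\end{cases}
\]
Lenz's construction, which places the points on mutually orthogonal circles and spheres, produces up to $\Omega(n^{\sigma(d)})$ simplices, all of the same size. If $k+1\leq d/2$ it matches the trivial bound $n^{k+1}$; for finer results on regular simplices see \cite{CDL,CL}. For larger $k$, the first general estimates were obtained in \cite{AAPS}.

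\begin{theorem}[Agarwal, Apfelbaum, Purdy, Sharir]
For $d\geq5$ and $\epsilon>0$, we have $S_{d-2,d}(n)=O(n^{d-8/5})$ and $S_{d-1,d}(n)=O(n^{d-72/55+\epsilon})$.
\end{theorem}

Triangles in $\RR^3$ and $\RR^4$ were studied further in \cite{SSZ,Do}. In high dimensions, the best bound we know of is that of Frankl and Kupavskii \cite{FK}. Building on work of Agarwal and Sharir \cite{AS}, they counted congruent copies and multiplied by $n^2$, which bounds the number of possible sizes.

\begin{theorem}[Frankl, Kupavskii]
For $d\geq4$ and $\epsilon>0$, we have $S_{k,d}(n)=O(n^{(5d+k+1)/8+2+\epsilon})$.
\end{theorem}

For $k$ close to $d$, this leaves the exponent somewhere between roughly $d/2$ and $3d/4+2$. We will show that the lower bound is the truth when $d\geq18$. Thus allowing all sizes at once gains only a constant factor over Lenz's construction.

\subsection{Induction with partitioning polynomials of bounded degree}
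Our starting point is Zahl's work \cite{Zahl} on rich lines in $\CC^d$. Like Solymosi and Tao \cite{ST}, Zahl applies the Guth--Katz theorem with a polynomial of constant degree and recurses in the cells. What he carries through the recursion is an alternative: either there are few incidences, or the configuration is linearly degenerate at some point.

We follow this plan for the spheres centered at one vertex of the simplex. As the recursion runs, such a sphere either keeps crossing the cells, and then each round improves the count, or it contains all the points of a cell, and this forces an orthogonality relation. The distinction between crossing and containing was already used, with cuttings, in \cite{AS,FK}. Polynomial partitions have the advantage that they control spheres of all dimensions simultaneously. The saving is therefore governed by the dimension of the set in which a vertex actually moves.

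\subsection{Statement of the theorem}
Put
\[
\kappa(d)=\frac{6(d+1)}{13}+\frac{56}{39d}.
\]
Then $\kappa(d)<(d+1)/2$ for $d\geq6$, and $\kappa(d)<\sigma(d)$ for $d=16$ and for all $d\geq18$.

\begin{theorem}\label{mainThm}
Let $d\geq6$, $1\leq k\leq d$ and $\epsilon>0$. Then
\[
S_{k,d}(n)=O_{d,\epsilon}\big(n^{\sigma(d)}+n^{\kappa(d)+\epsilon}\big).
\]
In particular, if $d=16$ or $d\geq18$, then $S_{k,d}(n)=O_d(n^{\sigma(d)})$.
\end{theorem}

The same bounds hold for similar copies of any finite pattern, because such a copy is determined by the image of a spanning simplex. For congruent copies, the exponent $\sigma(d)$ was conjectured by Erd\H{o}s and Purdy and by Agarwal and Sharir; see \cite[Conjecture 1]{FK}.

\begin{corollary}
Let $d=16$ or $d\geq18$, and let $1\leq k\leq 2\lfloor d/2\rfloor$. Then
\[
S_{k,d}(n)=\Theta_d\big(n^{\min(k+1,\sigma(d))}\big).
\]
\end{corollary}
\begin{proof}
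It remains to recall Lenz's construction. Write $\RR^d$ as an orthogonal sum of $s=\lfloor d/2\rfloor$ subspaces. All are planes, except that one is three-dimensional if $d$ is odd. On the unit circle of each plane, place $\Theta_d(n)$ points forming a set invariant under a quarter turn. On the unit sphere of the three-dimensional subspace, place $\Theta_d(n)$ points with $\Omega_d(n^{4/3})$ orthogonal pairs \cite{EHP}. Add the origin.

If $k+1\leq s$, take one point from each of $k+1$ subspaces. If $s<k+1\leq2s$, take a point or an orthogonal pair from each plane, and an orthogonal pair from the three-dimensional subspace. If $k=2s$, take a pair from every subspace together with the origin. In each case we obtain the required number of congruent simplices.
\end{proof}

\begin{rem}
We do not determine the order of $S_{k,d}(n)$ for $k+1>d/2$ when $3\leq d\leq15$ or $d=17$. For odd $d$ and $k=d$, the upper bound holds, but the construction gives only $\Omega(n^{(d-1)/2})$.
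\end{rem}

\subsection{Initial reductions}
Fix a $k$--simplex with edge lengths $\ell_{ij}$ and a set $P\subset\RR^d$ of $n$ points. A \emph{placement} of \emph{scale} $t>0$ is a tuple $x=(x_0,\ldots,x_k)\in P^{k+1}$ with $|x_i-x_j|=t\ell_{ij}$ for all $i,j$.

The \emph{axis} of a circle is the $(d-2)$--flat through its center orthogonal to its plane. A point off the axis is at any given distance from at most two points of the circle. A circle is \emph{rich} if it contains at least $n^{2/3}$ points of $P$. A placement is of \emph{Lenz type} if one of its vertices lies on a rich circle whose axis contains all the other vertices, with at most one exception.

Theorem \ref{mainThm} will follow from the next lemma.

\begin{lemma}\label{mainLem}
Let $d\geq3$ and $\epsilon>0$.
\begin{enumerate}
\item[(A)] The number of placements not of Lenz type is $O_{d,\epsilon}(n^{\kappa(d)+\epsilon})$.
\item[(B)] The number of these with prescribed scale and prescribed $x_0$ is $O_{d,\epsilon}(n^{6d/13+\epsilon})$.
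\end{enumerate}
\end{lemma}

We may assume $n\geq3^6$, so that $n^{2/3}\geq3\sqrt n$. If $X\subset P$ and each of the distinct circles $C_1,\ldots,C_q$ contains at least $n^{2/3}$ points of $X$, then
\begin{equation}\label{richCircles}
\sum_{i=1}^q|C_i\cap X|\leq2|X|.
\end{equation}
Indeed, two circles share at most two points, so the sum over any $q'$ of the circles is at most $|X|+q'(q'-1)$. This is impossible for $q'=\lceil|X|^{1/2}\rceil$. Hence $q<|X|^{1/2}$, and \eqref{richCircles} follows. In particular there are at most $2n^{1/3}$ rich circles.

We will also need the following statement, which is proved below for all $d\geq1$.
\begin{enumerate}
\item[$(G_d)$] Among $n$ vectors in $\RR^d$, there are $O_d(n^{\sigma(d)})$ tuples with any prescribed Gram matrix.
\end{enumerate}

Suppose that $d\geq4$ and that $(G_{d-2})$ and $(G_{d-3})$ hold. We count the placements of Lenz type. Since $n^2\leq n^{\sigma(d)}$, we may assume $k\geq2$. Fix the index $j$ of the vertex on the rich circle $C$, and the index $l$ of the exceptional vertex off the axis, if there is one. Call the remaining vertices \emph{axial}; there is at least one.

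Given $C$, take its center as the origin and let $\rho$ be its radius. An axial vertex satisfies $|x_i|^2+\rho^2=t^2\ell_{ij}^2$. Let $P_t$ be the set of points of $P$ on the axis that satisfy one of these equations. Then $\sum_t|P_t|\leq kn$. For each $t$, the axial vertices lie in $P_t$ and have a prescribed Gram matrix.

First suppose that $x_l$ is absent or lies in the plane of $C$. By \eqref{richCircles} there are at most $2n$ choices for $(C,x_j)$. For each $t$ there are $O_d(|P_t|^{\sigma(d-2)})$ choices for the axial vertices. These determine $|x_l|$ and $|x_l-x_j|$, which leaves at most two choices for $x_l$.

Otherwise, the projection $v$ of $x_l$ to the axis is nonzero. There are at most $2n^{4/3}$ choices for $(C,x_l)$, and for each $t$ at most two choices for $x_j$. The products $x_i\cdot v$ are now prescribed for all axial vertices. So these vertices are determined by their projections to the orthogonal complement of $v$ in the axis, and the projections have a prescribed Gram matrix. This leaves $O_d(|P_t|^{\sigma(d-3)})$ choices.

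We have $1+\sigma(d-2)=\sigma(d)$ and $4/3+\sigma(d-3)\leq\sigma(d)$. Hence there are $O_d(n^{\sigma(d)})$ placements of Lenz type of any one scale. If $d\geq5$, the exponents of $|P_t|$ are at least $1$, so \emph{the same bound holds for all scales together}.

We now prove $(G_d)$ by induction. A tuple with prescribed Gram matrix is determined by a maximal linearly independent subtuple, so we may assume the vectors are independent. The cases $d=1,2$ are immediate. For $d=3$, two of the vectors determine a third up to two choices, and a given distance occurs $O(n^{4/3})$ times among $n$ points of a two-dimensional sphere \cite{CEGSW}. For $d\geq4$, adjoin the origin as the vertex $x_0$. The placements of Lenz type have just been counted. The others are covered by Lemma \ref{mainLem}(B), since $6d/13<\sigma(d)$.

Thus $(G_d)$ always holds, and for $d\geq5$ there are $O_d(n^{\sigma(d)})$ placements of Lenz type in total. Together with Lemma \ref{mainLem}(A), this proves Theorem \ref{mainThm}.

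\subsection{Main proof ideas}
We measure all cardinalities as powers of $n$ and pin the vertices one at a time. A vertex $z$ is determined, up to reflection, by sufficiently many independent points at known distances from it. So pinning $z$ must reduce the freedom of the other vertices. This observation alone bounds the exponent by $1/2$ per dimension.

To do better, we choose the independent points from a common cell of an iterated polynomial partition. The gain is akin to the one in the Elekes--T\'oth bound for rich hyperplanes \cite{ET}. It may be interrupted by orthogonality, so we carry a linearly independent family of spheres through the induction. The outcome, Lemma \ref{frameLem}, charges $3/8$ for each dimension and at most $1/4$ for each sphere in the family.

Only circles can bring this rate up to $1/2$ per dimension. Rich circles that are not of Lenz type can be removed cheaply, and the rate then drops to $6/13$. For large $d$, the surplus $d/26$ pays for the first vertex and for the scale.

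\section{Preliminaries}
\subsection{Polynomial partitioning}
We write $Z(g)$ for the zero set of a polynomial $g$.

\begin{theorem}[Guth--Katz \cite{GK}, Theorem 4.1]\label{GKThm}
If $Q\subset\RR^e$ is finite and $D\geq1$, there is a nonzero polynomial $g$ of degree at most $D$ such that each component of $\RR^e\setminus Z(g)$ contains $O_e(D^{-e}|Q|)$ points of $Q$.
\end{theorem}

\begin{theorem}[Barone--Basu \cite{BaB}, special case]\label{BBThm}
Let $Y\subset\RR^d$ be a real variety of dimension at most $e$ defined by polynomials of degree at most $B$. If $\deg g\leq D$, then $Y$ meets $O_{d,B}(D^e)$ components of $\RR^d\setminus Z(g)$.
\end{theorem}

An \emph{$e$--sphere} is the intersection of a hypersphere with an $(e+1)$--flat. Single points count as $0$--spheres. A hypersphere \emph{crosses} a set if it meets the set but does not contain it. The next lemma is proved by the induction used in \cite{Zahl,ST}, with the zero set treated by projection as in \cite{MP}.

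\begin{lemma}\label{partLem}
For $d\geq2$ and $0<\epsilon<1$ there is a constant $C$ with the following property. For every $T\geq1$, every finite set $Q\subset\RR^d$ has a partition such that
\begin{enumerate}
\item[(a)] each $e$--sphere meets at most $CT^{e+\epsilon}$ parts;
\item[(b)] the parts crossed by any one hypersphere contain at most $CT^{-1+\epsilon}|Q|$ points in total.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove this for sets $Q$ contained in an irreducible variety $V\subset\CC^d$ of dimension $v$ and degree at most $B$, allowing $C$ to depend on $v$ and $B$. We use induction on $v$; the case $v=0$ is trivial. Let $D\geq2$ be a constant to be chosen. If $T\leq D$, the trivial partition works provided $C\geq D$. So let $T>D$, and assume inductively that the claim holds for $T/D$.

A generic real linear map $\pi\colon\RR^d\to\RR^v$ is injective on $Q$, and its complexification is dominant on $V$. Apply Theorem \ref{GKThm} to $\pi(Q)$ and put $G=g\circ\pi$. Then $G$ does not vanish identically on $V$. Each component (cell) of $\RR^d\setminus Z(G)$ contains at most $C_0D^{-v}|Q|$ points of $Q$, where $C_0$ denotes a sufficiently large constant depending only on $d$ and $B$. Partition the points in each cell using the parameter $T/D$.

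By B\'ezout's theorem, the remaining points lie on at most $BD$ irreducible varieties of dimension $v-1$ and degree at most $BD$. Assign each point to one of them, and partition each resulting set using the parameter $T$. Let $C'$ be the constant for these varieties.

By Theorem \ref{BBThm}, an $e$--sphere meets at most
\[
C_0D^e\cdot C(T/D)^{e+\epsilon}+BDC'T^{e+\epsilon}
\]
parts. A hypersphere whose equation vanishes on $V$ crosses no part. Any other hypersphere meets $V$ in a real variety of dimension at most $v-1$, so it contains points of $Q$ from at most $C_0D^{v-1}$ cells. The parts it crosses thus contain at most
\[
C_0^2D^{-1}\cdot C(T/D)^{-1+\epsilon}|Q|+C'T^{-1+\epsilon}|Q|
\]
points. Choose $D$ so that $C_0^2D^{-\epsilon}\leq1/2$, and then take $C\geq\max(D,2BDC')$.
\end{proof}

\subsection{Coarse dimension}\label{dimSec}
To avoid repeated pigeonholing we use Hrushovski's coarse pseudofinite dimension \cite{Hr}, in the form presented by Bays and Breuillard \cite[Section 2]{BB}.

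Fix $d$ and $k$. Consider a sequence of $k$--simplices and point sets $P_\nu\subset\RR^d$ with $n_\nu=|P_\nu|\to\infty$, each with a distinguished set of placements. Pass to a nonprincipal ultraproduct. The real field becomes a real closed field $K$, and we drop the index $\nu$. For a nonempty ultraproduct $X$ of sets $X_\nu$, let $\delta(X)\in[0,\infty]$ be the ultralimit of $\log|X_\nu|/\log n_\nu$. Thus $\delta(P)=1$.

We use a countable language containing the ordered field operations and symbols for $P$, the $\ell_{ij}$, and the distinguished placements. We close it, in countably many steps, under the following two additions for each formula $\varphi(y,u)$ and rational $\eta>0$.
\begin{itemize}
\item A predicate in $u$ expressing $|\varphi(\cdot,u)|\geq n^\eta$. This makes $\delta$ continuous in the sense of \cite{BB}.
\item If $y$ ranges over $\RR^d$, a function sending $(y,u)$ to a chosen representative of the part containing $y$, in a partition of $\varphi(\cdot,u)$ given by Lemma \ref{partLem} with $T=n^\eta$ (whenever that set is finite). Here $\epsilon=\epsilon_\nu$ tends to zero so slowly that $C=n^{o(1)}$.
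\end{itemize}

For finite tuples $a,A$ from $K$, let $\delta(a/A)$ be the infimum of $\delta(X)$ over the $A$--definable sets $X$ containing $a$. Juxtaposition denotes concatenation. Flats and spheres are identified with canonical tuples of coordinates. A \emph{copy of $a$ over $A$} is a tuple lying in the same $A$--definable sets as $a$. If $a'$ is such a copy, then by saturation every $b$ can be carried along: there is a $b'$ such that $a'b'$ is a copy of $ab$ over $A$. We use the following standard facts \cite{Hr,BB}.
\begin{enumerate}
\item[(D1)] $\delta(a/A)$ is unchanged when $(a,A)$ is replaced by a copy, and it does not increase when $A$ is enlarged. It vanishes if $a$ has only finitely many copies over $A$.
\item[(D2)] $\delta(ab/A)=\delta(a/A)+\delta(b/Aa)$.
\item[(D3)] Every nonempty $A$--definable set $X$ contains an $a$ with $\delta(a/A)=\delta(X)$. For any $a,A,B$ there is a copy $a'$ of $a$ over $A$ with $\delta(a'/AB)=\delta(a/A)$.
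\end{enumerate}
In the last situation we say that $a'$ is \emph{free from $B$ over $A$}. For tuples of finite coarse dimension put
\[
I(a;b/A)=\delta(a/A)-\delta(a/Ab).
\]
By (D2) this is symmetric in $a$ and $b$, and it does not increase when $a$ is replaced by a tuple definable over $Aa$. Also, adjoining to $A$ a tuple $F$ with $\delta(F/A)=0$ changes no coarse dimensions.

\subsection{Linear algebra}
Let $y$ be a vector over $K$ with $\delta(y/A)<\infty$. The flats $F\ni y$ with $\delta(F/A)=0$ are closed under intersection, so there is a smallest one. We call it $\hull(y/A)$. It can only shrink when $A$ is enlarged, it is a point exactly when $\delta(y/A)=0$, and its formation commutes with taking copies. If $y$ lies on an $A$--definable hypersphere, then $\hull(y/A)$ cannot be a line.

\begin{lemma}\label{moveLem}
Suppose $\delta(yw/A)<\infty$, and let $E$ be a flat that does not contain $\hull(y/A)$. For every $B$ there is a copy $y'w'$ of $yw$ over $A$ that is free from $B$ over $A$ and satisfies $y'\notin E$.
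\end{lemma}
\begin{proof}
Let $F=\hull(y/A)$, and take a copy $y'w'$ over $AF$ that is free from $BE$ over $AF$. It is also free from $BE$ over $A$, and $\hull(y'/A)=F$. Suppose that $y'\in E$.

Consider the flats $E_1$ with $y'\in E_1\subset E$, $\delta(E_1/A)<\infty$ and $I(y';E_1/A)=0$. One such flat is the affine span of $E\cap X$, where $X\ni y'$ is $A$--definable and $\delta(X)<\infty$. Choose $E_1$ of least dimension, and let $E_2$ be a copy of $E_1$ over $Ay'$ that is free from $E_1$ over $Ay'$. Then
\[
\delta(y'E_1E_2/A)=\delta(y'/A)+2\delta(E_1/A),
\]
so $I(y';E_1E_2/A)=0$. Thus $E_1\cap E_2$ is among the flats considered, and minimality gives $E_2=E_1$. Therefore $\delta(E_1/A)=\delta(E_2/Ay'E_1)=0$. This implies $F\subset E_1\subset E$, a contradiction.
\end{proof}

For a point $y\in K^d$ we write $\hat y=(1,y)\in K^{d+1}$. A direction $v\in K^d$ is identified with $(0,v)$.

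\section{Proof of Lemma \ref{mainLem}, Step 1: Removing rich circles}
We work in the setting of Section \ref{dimSec}. Fix a placement $x\in P^{k+1}$ of scale $t$. A \emph{base} is a pair $(A,J)$, where $J\subset\{0,\ldots,k\}$ and $A$ is a tuple of finite coarse dimension that includes $t$ and the $x_j$ with $j\in J$. These vertices are called \emph{pinned}. All edge lengths of $x$ are definable over $A$.

For $j\notin J$, an \emph{item of type $j$} is one of the following. Each item comes with a subspace $L\subset K^{d+1}$ and a number $\gamma\geq0$.
\begin{itemize}
\item A \emph{point} is a copy $y$ of $x_j$ over $A$. Here $L$ is spanned by $\hat y$, and $\gamma=0$.
\item A \emph{block} is a copy $y$ of $x_j$ over $A$, together with a tuple $w$ of finite coarse dimension such that $\gamma=\delta(y/Aw)>0$. Here $L$ is the space of directions of $\hull(y/Aw)$.
\end{itemize}
The \emph{rank} of the item is $r=\dim L$, and its \emph{weight} is $3r\,\delta(x_j/A)+2\gamma$. A block is \emph{round} if $y$ lies on an $Aw$--definable hypersphere. Round blocks have rank at least two, and all blocks are round if $J\neq\emptyset$.

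A \emph{frame} $\F$ is a family of items whose subspaces, together with the vectors $\hat x_j$ for $j\in J$, are linearly independent. Its ranks therefore sum to at most $d+1-|J|$. We write $\wt(\F)$ for its total weight.

\begin{lemma}\label{frameLem}
Let $(A,J)$ be a base, let $Z\subset\{0,\ldots,k\}\setminus J$, and let $\eta>0$. There is a frame $\F$ containing an item of type $l$ for each $l\in Z$, such that
\[
8\,\delta(x/A)\leq\wt(\F)+2\sum_{l\in Z}\delta(x_l/A)+\eta.
\]
Moreover, either every block of $\F$ is round, or $\F$ has only one block.
\end{lemma}

Section \ref{frameSec} is devoted to this lemma. We first draw its consequence for placements not of Lenz type. Put $\theta=9/13$.

\begin{lemma}\label{rateLem}
Let $d\geq3$, and suppose $x$ is not of Lenz type. Let $(A,J)$ be a base, and suppose $\delta(x_j/A)\leq\mu\leq1$ for all $j$. Then
\[
\delta(x/A)\leq(d+1-|J|)\,\frac{3\mu+\theta}{8}.
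\]
\end{lemma}
\begin{proof}
Put $N=d+1-|J|$. We enlarge the base in rounds. Along the way we \emph{mark} some vertices, whose coarse dimension over the current base will be less than $\mu-\theta\leq4/13$.

Let $B$ be the current tuple of parameters; initially $B=A$. Suppose some vertex $x_j$ lies on a circle $C$ with $\delta(x_j/BC)>\theta$. Every $B$--definable set $X\subset P$ containing $x_j$ then satisfies $|C\cap X|\geq n^{2/3}$. By \eqref{richCircles}, $\delta(Cx_j/B)\leq\delta(X)$. Taking the infimum over $X$ gives $\delta(C/Bx_j)=0$.

Since $C$ is rich and $x$ is not of Lenz type, there are two vertices other than $x_j$ off the axis of $C$. If $x_l$ is either of them, then $\delta(x_j/BCx_l)=0$. Hence
\[
0\leq\delta(x_l/Bx_j)=\delta(x_l/BCx_j)=\delta(x_l/BC)-\delta(x_j/BC)<\mu-\theta.
\]
This also shows that $\delta(x_l/B)>\theta$. So none of the three vertices has been pinned or marked before. We pin $x_j$, mark the other two, and repeat.

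Suppose the process stops after $q$ rounds, with parameters $B$. Then $\delta(x/A)\leq q\mu+\delta(x/B)$. Apply Lemma \ref{frameLem} to the final base, with $Z$ the set of $2q$ marked indices. If the frame has a block that is not round, then $J=\emptyset$, $q=0$, and there is no other block. Its weight is then at most $3N\mu+2\leq N(3\mu+\theta)$, which suffices.

Otherwise, every item satisfies $2\gamma\leq\theta r$. This is clear for points, and it holds for $r\geq3$ because $3\theta>2$. If $r=2$, then $y$ lies on a circle $C$ with $\delta(y/BC)\geq\gamma$. Carrying $C$ along to the corresponding vertex of $x$ shows that $\gamma\leq\theta$, since the process has stopped. Thus each item has weight at most $r(3\mu+\theta)$.

For each $l\in Z$, select one item of type $l$ and put $a=\delta(x_l/B)$. Its weight plus $2a$ is at most
\[
5a+(r-1)(3\mu+\theta).
\]
For a point this is an equality, and for a block it follows from $r\geq2$ and $2\gamma\leq2a<\theta$. The ranks sum to at most $N-q$, so letting $\eta\to0$ yields
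\[
8\,\delta(x/A)\leq8q\mu+10q(\mu-\theta)+(N-3q)(3\mu+\theta)=N(3\mu+\theta)+q(9\mu-13\theta).
\]
The last term is nonpositive.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mainLem}]
If either part fails, take a sequence of counterexamples with unbounded implied constants, and distinguish the placements being counted. By (D3), the ultraproduct contains a placement $x$, not of Lenz type, with $\delta(x)>\kappa(d)$ in case (A), or $\delta(x)>6d/13$ in case (B). Put $\lambda=(3+\theta)/8=6/13$.

In case (B) we have $\delta(tx_0)=0$. Lemma \ref{rateLem}, with $J=\{0\}$ and $\mu=1$, gives $\delta(x)\leq\lambda d$, a contradiction.

In case (A), relabel so that $h=\delta(x_0/t)$ is the largest of the numbers $\delta(x_j/t)$. Write $\max_{j\neq0}\delta(x_j/tx_0)=1-b$. Any two vertices determine $t$ and have joint coarse dimension at most $2$. Therefore
\[
\delta(t)+h\leq1+b.
\]
Apply Lemma \ref{rateLem} first with $A=t$ and $J=\emptyset$, and then with $A=tx_0$ and $J=\{0\}$. Since $h\leq1$ and $3(d+1)/8\geq1$, we obtain
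\begin{align*}
\delta(x)&\leq\delta(t)+(d+1)\frac{3h+\theta}{8}\leq\lambda(d+1)+b,\\
\delta(x)&\leq\delta(t)+h+d\,\frac{3(1-b)+\theta}{8}\leq\lambda d+1-\Big(\frac{3d}{8}-1\Big)b.
\end{align*}
The first bound increases with $b$ and the second decreases. Both equal $\kappa(d)$ at $b=56/(39d)$. Hence $\delta(x)\leq\kappa(d)$, again a contradiction.
\end{proof}

\section{Proof of Lemma \ref{mainLem}, Step 2: Proof of Lemma \ref{frameLem}}\label{frameSec}
\begin{proof}[Proof of Lemma \ref{frameLem}]
We use induction on the number of unpinned vertices. If there are none, the empty frame works. Otherwise let $z=x_{j_0}$ be an unpinned vertex for which $h=\delta(z/A)$ is largest. Put
\[
A'=Az,\qquad J'=J\cup\{j_0\},\qquad Z'=Z\setminus\{j_0\}.
\]
Fix a rational $\eta>0$, and let $\F'$ be the frame supplied by the induction hypothesis for $(A',J')$, $Z'$ and $\eta$. We have $\delta(x/A)=h+\delta(x/A')$, and $\eta$ is arbitrary. So it is enough to construct a frame $\F$ over $(A,J)$, with the required types and roundness, such that
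\begin{equation}\label{goal}
\wt(\F)-\wt(\F')+2\sum_{l\in Z'}I(x_l;z/A)\geq8h-O_d(\eta).
\end{equation}

Denote the data of the $i$th item of $\F'$ by $y_i,w_i,L_i,r_i,\gamma_i$, where $w_i$ is empty for a point. Put $a_i=\delta(y_i/A)\leq h$ and $I_i=I(y_i;z/A)$. Then
\begin{equation}\label{oldWeight}
\wt(\F')=\sum_i\big(3r_i(a_i-I_i)+2\gamma_i\big).
\end{equation}

\medskip\noindent\emph{Separating the items.}
For each block, append $\hull(y_i/A'w_i)$ to $w_i$. Let $\pi_i$ be the Pl\"ucker vector of $L_i$, with first nonzero coordinate $1$; it is definable from $y_iw_i$. Consider the elements of $\bigwedge^{r_i}K^{d+1}$ whose wedge product with all the other $\pi_{i'}$ and all $\hat x_j$, $j\in J'$, is zero. They form a linear subspace that does not contain $\pi_i$. By Lemma \ref{moveLem}, we can replace the $i$th item by a copy over $A'$ that is free from the other items over $A'$, and still have a frame of the same weight. After doing this for each $i$ in turn,
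\begin{equation}\label{separate}
\delta\big((y_iw_i)_i/A'\big)=\sum_i\delta(y_iw_i/A').
\end{equation}

\medskip\noindent\emph{Partitioning a block.}
Fix a block and suppress its index. Let $S$ be the hypersphere with center $z$ passing through $y$. Its radius is definable over $A$. Choose an $A$--definable set $Q_0\subset P$ containing $y$, with $\delta(Q_0)\leq a+\eta$. Partition $Q_0$ by Lemma \ref{partLem} with $T=n^\eta$, partition each part in the same way, and continue. These partitions are $A$--definable; they do not depend on $z$.

Let $Q_p$ be the part containing $y$ after $p$ rounds, and let $c_p$ be its representative, with $c_0$ empty. Over $A$, any point of $Q_p$ determines $c_0,\ldots,c_p$. Put $\iota_p=I(c_p;z/A)$, so that $\iota_p\leq I$. We claim that
\begin{equation}\label{crossGain}
Q_p\not\subset S\quad\Longrightarrow\quad\iota_p\geq(p-1)\eta.
\end{equation}
To see this, let $U$ be the union of the parts from round $p$ that are crossed by $S$. A crossed part has a crossed parent, so Lemma \ref{partLem}(b) gives $\delta(U)\leq a+\eta-p\eta$. Let $y'$ be a copy of $y$ over $Ac_p$ that is free from $z$ over $Ac_p$. Then $y'\in Q_p\subset U$, and $U$ is $A'$--definable. Hence
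\[
a-\iota_p=\delta(c_p/A')+\delta(y/Ac_p)=\delta(y'/A')\leq\delta(U),
\]
which proves \eqref{crossGain}. In particular there is a least $s\geq0$ with $Q_s\subset S$.

For $0\leq p\leq s$, let $F_p=\hull(y/A'wc_p)$ and $r(p)=\dim F_p$. These flats decrease with $p$, none is a line, and $r(0)=r$. Applying Lemma \ref{partLem}(a) to the sphere $F_p\cap S$ gives
\begin{equation}\label{loss}
\delta(c_{p+1}/A'wc_p)\leq\eta\max(r(p)-1,0).
\end{equation}
For $1\leq m\leq r$, let $p_m$ be the largest $p\leq s$ with $r(p)\geq m$. Put $\rho=r(s)$. If $m>\rho$, then $p_m<s$. In that case set $\tau_m=(p_m+1)\eta$, so that by \eqref{crossGain},
\begin{equation}\label{times}
\tau_m-2\eta\leq\iota_{p_m}\leq I.
\end{equation}

We say that the block \emph{survives} if $\rho>0$, in which case $\rho\geq2$. Put $\chi=1$ if it survives and $\chi=0$ otherwise. We now define numbers $\beta$ and $g$ satisfying
\begin{equation}\label{key}
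3g\geq2(\gamma-\beta)+2\chi I-O_d(\eta).
\end{equation}

If the block does not survive, put $\beta=0$ and $g=\sum_{m=2}^r\iota_{p_m}$. Here $\delta(y/A'wc_s)=0$, so summing \eqref{loss} gives $\gamma\leq\sum_{m=2}^r\tau_m$. Now \eqref{key} follows from \eqref{times}.

If the block survives, let $p^*$ be the least $p$ with $F_p=F_s$, and put
\[
\beta=\delta(y/A'wc_{p^*})>0,\qquad g=(\rho-1)I+\sum_{m>\rho}\iota_{p_m}.
\]
Write $\tau^*=p^*\eta$ and $\Sigma=\sum_{m>\rho}\tau_m$. Then $\tau^*=0$ if $\rho=r$, and $\tau^*=\tau_{\rho+1}$ otherwise. In both cases $\tau^*\leq\Sigma$ and $\tau^*\leq I+2\eta$. Summing \eqref{loss} over $p<p^*$ gives $\gamma-\beta\leq(\rho-1)\tau^*+\Sigma$. Therefore
\begin{align*}
3g-2(\gamma-\beta)-2I&\geq(3\rho-5)I+\Sigma-2(\rho-1)\tau^*-O_d(\eta)\\
&\geq(3\rho-5)I-(2\rho-3)\tau^*-O_d(\eta)\\
&\geq(\rho-2)I-O_d(\eta),
\end{align*}
which proves \eqref{key}. For items that are points we put $\beta=g=\chi=0$, and \eqref{key} is trivial.

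\medskip\noindent\emph{Trading directions for points.}
For each block, choose a basis $v_1,\ldots,v_r$ of $L$ such that $v_1,\ldots,v_{r(p)}$ span the directions of $F_p$ for every $p\leq s$. Let $M$ consist of all these vectors and the vectors $\hat y_i$ of the points of $\F'$. Then $M\cup\{\hat x_j:j\in J'\}$ is linearly independent.

We replace the vectors $v_m$ with $m>\rho$, one at a time and in every block. Let $E$ be the set of $q\in K^d$ such that $\hat q$ lies in the span of $M\setminus\{v_m\}$ and the $\hat x_j$, $j\in J'$. Since $v_m$ is a direction of $F_{p_m}$, the flat $E$ does not contain $F_{p_m}$. So it does not contain the larger flat $\hull(y/A'c_{p_m})$. By Lemma \ref{moveLem}, there is a copy $y'\notin E$ of $y$ over $A'c_{p_m}$ that is free, over $A'c_{p_m}$, from everything chosen so far. Replace $v_m$ by $\hat y'$. This preserves linear independence.

At the end, the $i$th item accounts for exactly $r_i$ vectors of $M$. For a surviving block, $\rho$ of these span the directions of $F_s$. They lie in the span of the differences of points of $Q_s$, because the affine span of $Q_s$ is $Ac_s$--definable and so contains $F_s$. Every other vector comes from a copy of $y_i$ over $A'$; we call these copies the \emph{points of $M$}.

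For a block, let $R_i$ consist of $c_{p_1}$ and its new points. For a point of $\F'$, let $R_i=y_i$. Put $R=(R_i)_i$. For a block and for $B=A$ or $B=A'$, we have
\[
\delta(R_i/B)\leq\delta(c_{p_1}/B)+\sum_{m>\rho}\delta(y/Bc_{p_m}).
\]
By \eqref{separate} and the freeness of the new points, equality holds for $B=A'$, and
\begin{equation}\label{records}
\delta(R/A')=\sum_i\delta(R_i/A').
\end{equation}
Since $\delta(y/Ac_p)-\delta(y/A'c_p)=I-\iota_p$, it follows that
\[
I(R_i;z/A)\leq\iota_{p_1}+\sum_{m>\rho}(I-\iota_{p_m})\leq rI-g.
\]
For a point, $I(R_i;z/A)=I=rI-g$. Put $h_0=\delta(z/AR)$. Using \eqref{records} and $\delta(R/A)\leq\sum_i\delta(R_i/A)$, we conclude that
\begin{equation}\label{purchase}
h-h_0=I(R;z/A)\leq\sum_i(r_iI_i-g_i).
\end{equation}

If $h_0=0$, let $M^+=M\cup\{\hat z\}$. If $h_0>0$, we claim that a second copy of $z$ can be added. Any copy $z'$ of $z$ over $AR$ has the same distances as $z$ to the points of $M$, to the $x_j$ with $j\in J$, and to all points of $Q_s$ for each surviving block. Hence $z'-z$ is orthogonal to the space $\Lambda$ of directions in the span of $M$ and the $\hat x_j$, $j\in J$.

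Suppose that $\hat z'$ lies in the span of these vectors and $\hat z$. If $M$ has no points and $J=\emptyset$, then $z'-z\in\Lambda$, so $z'=z$. Otherwise, adjoining $\hat z$ enlarges $\Lambda$ by one dimension, so $z'$ lies on a fixed line through $z$, and it also lies on a fixed hypersphere. Either way there are at most two such $z'$. Since $h_0>0$, there are infinitely many copies, so we can choose $z'$ outside this span and let $M^+=M\cup\{\hat z,\hat z'\}$.

In both cases $M^+\cup\{\hat x_j:j\in J\}$ is linearly independent. Give the vectors from the $i$th item the \emph{value} $a_i$, and give $\hat z$ and $\hat z'$ the value $h$. Every value is at most $h$, and the total value of $M^+$ is at least $\sum_ir_ia_i+h+h_0$.

\medskip\noindent\emph{The new frame.}
We \emph{protect} certain vectors of $M$. For each surviving block, protect $v_1,\ldots,v_\rho$. For each $l\in Z'$, select an item of $\F'$ of type $l$; unless it is a surviving block, protect one of its points in $M$. Let $u$ consist of the protected points and the representatives $c_s$ of the surviving blocks.

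The entries of $u$ belong to different tuples $R_i$, and an entry $u_i$ from $R_i$ satisfies $I(u_i;z/A)\leq I_i$. By \eqref{records}, $\delta(u/A')=\sum\delta(u_i/A')$. Hence
\begin{equation}\label{newGamma}
\gamma_*:=\delta(z/Au)\geq h-\sum_i\chi_iI_i-\sum_{l\in Z'}I(x_l;z/A).
\end{equation}

Let $L_*$ be the space of directions of $\hull(z/Au)$. Let $\Lambda_*$ be spanned by the differences of points within each set $Q_s$ of a surviving block, together with the differences among the protected points and the $x_j$, $j\in J$. The distances from $z$ to all these points are definable over $A$, so the flat $z+\Lambda_*^\perp$ is $Au$--definable. Thus $L_*\perp\Lambda_*$. Every direction in the span of the protected vectors and the $\hat x_j$, $j\in J$, belongs to $\Lambda_*$. So this span meets $L_*$ only in $0$.

By the exchange lemma, we can therefore add a basis of $L_*$ to $M^+$ and restore linear independence, modulo the $\hat x_j$ with $j\in J$, by discarding at most $\dim L_*$ unprotected vectors of $M^+$. Give the added vectors the value $h$. The total value does not decrease. The resulting vectors define a frame $\F$ over $(A,J)$, with the following items.
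\begin{itemize}
\item Each surviving block gives the block $(y,\,zwc_{p^*})$, of rank $\rho$, whose number $\gamma$ is now $\beta$.
\item If $\gamma_*>0$, there is the block $(z,u)$, with subspace $L_*$.
\item Every point of $M^+$ that was not discarded is a point of $\F$.
\end{itemize}
Each type in $Z'$ occurs, by protection. The type $j_0$ occurs as well, since if $\gamma_*=0$ then nothing is discarded. The surviving blocks are round because $y\in S$. The block $(z,u)$ is round if $u$ is nonempty, and otherwise it is the only block.

Finally,
\[
\wt(\F)\geq3\Big(\sum_ir_ia_i+h+h_0\Big)+2\sum_i\beta_i+2\gamma_*.
\]
By \eqref{oldWeight} and \eqref{newGamma}, the left side of \eqref{goal} is at least
\[
5h+3\Big(h_0+\sum_ir_iI_i\Big)-2\sum_i(\gamma_i-\beta_i+\chi_iI_i).
\]
By \eqref{purchase} and then \eqref{key}, this is at least
\[
8h+\sum_i\big(3g_i-2(\gamma_i-\beta_i)-2\chi_iI_i\big)\geq8h-O_d(\eta).
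\]
This proves \eqref{goal} and closes the induction.
\end{proof}

\end{document}
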